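\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Topological central points that are Tverberg points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a continuous map of a simplex with $N\ge N_0(d)$ vertices to a $d$-dimensional metric space, we find a central point lying in the images of $\lfloor N/(d+1)\rfloor$ pairwise disjoint faces. This number is optimal, and no prime power assumption is made. For maps to the plane we prove the topological Tverberg conjecture for every number of parts.
\end{abstract}

\maketitle

\section{Introduction}

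Our starting point is the following theorem of Karasev~\cite{kar}, whose affine case is the discrete Neumann--Rado theorem. Dimension always means covering dimension.

\begin{thm*}[The topological central point theorem]
Every continuous map from the simplex $\Delta^{(d+1)(r-1)}$ to a $d$-dimensional metric space has a \emph{central point}, that is, a point lying in the image of every face of dimension $d(r-1)$.
\end{thm*}

Further proofs and variants are given in~\cite{toric,deo,crabb,hh}. The affine case has a much stronger form, Tverberg's theorem. Call a point \emph{$r$-Tverberg} if it lies in the images of $r$ pairwise disjoint faces. For continuous maps the following is known.

\begin{thm*}[Tverberg points for prime powers]
Let $r$ be a prime power. Every continuous map $\Delta^{(d+1)(r-1)}\to\mathbb R^d$ has an $r$-Tverberg point. So does every continuous map from $\Delta^{(d+1)r-1}$ to a $d$-dimensional metric space.
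\end{thm*}

The first claim is proved in~\cite{bss,oz,vol}, and Sober\'on~\cite{sob} recently combined it with the central point property. The second is \cite[Theorem~5.2]{kar} and rests on work of Volovikov.

For other $r$ the first claim is false in high dimensions~\cite{mw,frick,bfz}, already for $d\ge 2r+1$~\cite{amsw}. The planar case, studied by Sch\"oneborn and Ziegler~\cite{sz}, has remained open. Blagojevi\'c, Frick and Ziegler conjectured, as part of \cite[Conjecture~5.5]{bfz}, that $(d+1)r$ vertices suffice for maps to $\mathbb R^d$ and all $r$. Frick and Sober\'on~\cite{fs} verified this when $r+1$ is a prime power or $2r+1$ is prime, but their argument for general $r$ has a gap, as their erratum explains.

Our main result says that in a large simplex the central point can be chosen to be a Tverberg point of the best possible order:

\begin{thm}\label{main}
For every $d\ge1$ there are $N_0$ and $C$ with the following property. Let $N\ge N_0$ and let $f:\Delta^{N-1}\to W$ be a continuous map to a $d$-dimensional metric space. Then there is $y\in W$ such that the family $H$ of $d$-dimensional faces $\sigma$ with $y\in f(\sigma)$
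\begin{itemize}
\item[(a)] contains $\lfloor N/(d+1)\rfloor$ pairwise disjoint faces;
\item[(b)] carries weights $0\le w(\sigma)\le CN^{-d}$ with $\sum_{\sigma\ni v}w(\sigma)=1$ for every vertex $v$.
\end{itemize}
\end{thm}

By (b), any set of fewer than $N/(d+1)$ vertices is disjoint from some $\sigma\in H$. Thus $y$ is central when $N=(d+1)(r-1)+1$. The central point theorem for small $r$ follows as well, on replacing every vertex by the same large number of copies. Part (b) also shows that $H$ contains a positive fraction of all $d$-faces, as in Gromov's overlap theorem~\cite{gro}, though with a worse constant. The number in (a) cannot be increased for any $N$, by \cite[Theorem~5.1]{kar}. Part (a) proves the conjectured bound of $(d+1)r$ vertices for all $r\ge r_0(d)$, and for all $d$-dimensional targets. We do not know whether (a) holds for every $N$, and we give no estimate of $N_0$.

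For the plane we get the strongest conclusion in the whole range:

\begin{thm}\label{plane}
For every $r\ge2$, every continuous map $\Delta^{3(r-1)}\to\mathbb R^2$ has an $r$-Tverberg point.
\end{thm}

This is the topological Tverberg conjecture for $d=2$. The point is central, since deleting $r-1$ vertices leaves one of the $r$ faces intact.

Theorem~\ref{main} is proved in Sections~\ref{hyper-sec}--\ref{main-sec} by combining the Hopf trace formula with hypergraph matchings. Theorem~\ref{plane} is proved independently in Sections~\ref{switch-sec} and~\ref{plane-sec}, using matchings in graphs.

\section{Weighted hypergraphs}\label{hyper-sec}

In Sections~\ref{hyper-sec}--\ref{main-sec} the number $d$ is fixed, $N$ is large, $V$ is the vertex set of $\Delta=\Delta^{N-1}$, and
$$
k=d+1,\qquad R=2k\,(k+1)!,\qquad \varepsilon=R^{-k-2},\qquad C=(k+1)/\varepsilon .
$$
A \emph{hypergraph} is a family of $k$-element subsets of $V$, called edges. Two edges are \emph{adjacent} if they have $k-1$ common vertices, and \emph{components} are taken with respect to this adjacency. For $J\subseteq H$, let $\bar J$ consist of $J$ and the edges of $H$ adjacent to an edge of $J$.

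\begin{defn}
A \emph{weighting} of $H$ is a function $w:H\to[0,CN^{-d}]$, extended by zero outside $H$. We write $w(B)=\sum_{\sigma\in B}w(\sigma)$. A weighting is \emph{perfect} if $\sum_{\sigma\ni v}w(\sigma)=1$ for all $v\in V$. A hypergraph is \emph{central} if it has a perfect weighting.
\end{defn}

\begin{defn}\label{red-def}
A hypergraph $H$ is \emph{reducible} if there is $B\subseteq H$ such that $w(B)<N/(2k^2)$ for every perfect weighting $w$ of $H$, and $\bar J$ is not central for any component $J$ of $H\setminus B$.
\end{defn}

A hypergraph that is not central is reducible, with $B=H$.

\begin{defn}
We say that $J$ \emph{has exchanges in} $H$ if for all $\sigma\in J$ and $v\in V\setminus\sigma$ there is $u\in\sigma$ with $\sigma-u+v\in H$.
\end{defn}

The support of a $d$-cocycle of $\Delta$ has exchanges in itself. So does the family of all $k$-sets containing a given set of fewer than $k$ vertices.

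The greedy choice in the next proof is modelled on the choice of cone vertices in Gromov's argument~\cite{gro,kargro}.

\begin{lem}\label{section}
Let $Y$ be a finite regular cell complex of dimension at most $k$. Suppose each cell $c$ is assigned hypergraphs $J_c,B_c\subseteq H_c$, all three of which can only grow when $c$ is replaced by its face. Suppose that $J_c$ has exchanges in $H_c$, and that $w(B_c)<N/(2k)$ for every perfect weighting $w$ of $H_c$.

Then there is a simplicial map $s$ from a subdivision of $Y$ to $\Delta$ with the following property. The image of any simplex lying in a closed cell $c$ is contained in a $(k+1)$-element subset of $V$ that contains no edge of $J_c$ or contains no edge of $B_c$.
\end{lem}

\begin{proof}
For $a\in\mathbb R^V$ write $a(X)=\sum_{v\in X}a(v)$. Let $\mathcal W_c$ be the compact convex set of weightings of $H_c$ with $w(H_c)=N/k$ and $w(B_c)\ge N/(2k)$. None of them is perfect. By the separation theorem, the convex set
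$$
A_c=\Big\{a\in\mathbb R^V:\ \sum_\sigma w(\sigma)a(\sigma)>a(V)\ \text{ for all } w\in\mathcal W_c\Big\}
$$
is nonempty. It can only shrink when we pass to a face. So there is a continuous map $y\mapsto a_y$ on $Y$ taking every closed cell $c$ into $A_c$. Let $t_y$ be the $\lceil N/(2k)\rceil$-th smallest coordinate of $a_y$, and put $Q(y)=\{v:a_y(v)\le t_y\}$. Then $|Q(y)|\ge N/(2k)$.

Let $c=c(y)$ be the open cell containing $y$. We claim that one of $J_c,B_c$ has fewer than $\varepsilon N^k$ edges inside $Q(y)$. Suppose not, and put $L=\{v:a_y(v)<t_y\}$, so that $|L|<N/(2k)$. By the exchange condition, each $v\in L$ lies in at least $\varepsilon N^d$ edges of $H_c$ inside $Q(y)$. Spread weight $1$ evenly over these edges, for each $v\in L$. Then spread additional weight $N/k-|L|$ evenly over the edges of $B_c$ inside $Q(y)$. The result $w$ belongs to $\mathcal W_c$ by the choice of $C$, but
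$$
\sum_\sigma w(\sigma)a_y(\sigma)\le a_y(L)+d|L|t_y+(N/k-|L|)kt_y=a_y(L)+(N-|L|)t_y\le a_y(V).
$$
This proves the claim.

For $y'$ near $y$ we have $Q(y')\subseteq Q(y)$, and $c(y)$ is a face of $c(y')$. Take a triangulation refining the cells, so fine that the closed star of each vertex $p$ lies in such a neighborhood of some point $y_p$. Let $E_p$ be the set of tuples in $Q(y_p)^{k+1}$ that have a repeated entry or whose entries contain both an edge of $J_{c(y_p)}$ and an edge of $B_{c(y_p)}$. By the claim,
$$
|E_p|\le (k+1)!\,\varepsilon N^{k+1}+O(N^k)<(N/R)^{k+1}.
$$

For each simplex $\theta$ of the triangulation, in order of increasing dimension, we choose $s(\theta)\in Q(\hat\theta)$, where $\hat\theta$ is the barycenter. We require that for every flag $p=\theta_0\subset\dots\subset\theta_i=\theta$ with $\dim\theta_h=h$, fewer than $(N/R)^{k-i}$ tuples of $E_p$ begin with $s(\theta_0),\dots,s(\theta_i)$. By induction each flag forbids fewer than $N/R$ values of $s(\theta)$. There are at most $(k+1)!$ flags, so fewer than $N/(2k)$ values are forbidden and the choice is possible.

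This defines $s$ on the barycentric subdivision. For every flag as above, the sequence $s(\theta_0),\dots,s(\theta_i)$ extends to a tuple in $Q(y_p)^{k+1}\setminus E_p$. If the flag lies in the closed cell $c$, then $c(y_p)$ is a face of $c$, and this tuple gives the required set.
\end{proof}

\section{Matchings in irreducible hypergraphs}\label{match-sec}

We use Kahn's form~\cite{kahn} of the Frankl--R\"odl--Pippenger theorem:

\begin{lem}\label{nibble}
For every $k$ and $\eta>0$ there is $\eta'>0$ such that the following holds. Suppose the edges of a $k$-uniform hypergraph carry nonnegative weights with total $t$. If the edges through any vertex weigh at most $1$ in total, and those through any pair of vertices at most $\eta'$, then there is a matching of at least $(1-\eta)t$ edges.
\end{lem}

The first two steps below follow the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{rrs}, in the lattice form developed by Han~\cite{han} from ideas of~\cite{km,lm}.

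\begin{lem}\label{matching}
For large $N$, every irreducible hypergraph has a matching of $q=\lfloor N/k\rfloor$ edges.
\end{lem}

\begin{proof}
Suppose there is a sequence of counterexamples $H$ with $N\to\infty$. The symbols $o,O,\Omega$ refer to this sequence, and we pass to subsequences freely.

\emph{Step 1: a partition of $V$.} Fix a perfect weighting $w_0$ of $H$, and let $G$ consist of the edges of weight at least $N^{-d}/2$. Every vertex lies in at least $N^d/(2C)$ edges of $G$. Put $\alpha=\lceil4C\rceil$. Call $u,v\in V$ \emph{neighbors} if there are at least $N^d/\alpha^2$ sets $\rho$ of size $d$ with $\rho+u,\rho+v\in G$. Every vertex is its own neighbor. By inclusion--exclusion, any $\alpha$ vertices include two distinct neighbors.

Every nonempty $X\subseteq V$ has a subset $A$ with $|A|\ge3^{-\alpha}|X|$ in which each vertex has at least $2|A|/3$ neighbors. Indeed, as long as some vertex violates this, we pass to the set of its non-neighbors, and this happens fewer than $\alpha$ times.

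Choose such a set $A_1$ in $V$, and let $V_1\supseteq A_1$ consist of the vertices with at least $|A_1|/\alpha$ neighbors in $A_1$. Repeat this in $V\setminus V_1$ to get $A_2\subseteq V_2$, and so on. There are fewer than $\alpha$ rounds, since otherwise we could pick pairwise non-neighbors from $A_\alpha,\dots,A_1$, in this order. We get a partition $V=V_1\sqcup\dots\sqcup V_m$ with $m$ constant. Any two vertices of $V_i$ are joined by at least $|A_i|^3/(3\alpha^2)=\Omega(|V_i|^3)$ walks of length $4$ in the graph of neighbors.

The \emph{type} of $X\subseteq V$ is the vector $(|X\cap V_i|)_i$. For each type, the maximal weight that a perfect weighting gives to the edges of this type may be assumed to be either $\Omega(N)$ or $o(N)$. Let $T$ be the set of types of the first kind, and let $\Lambda\subseteq\mathbb Z^m$ be the lattice they generate. Averaging $w_0$ with the maximizers, we get a perfect weighting $w_1$ that gives weight $\Omega(N)$ to each type in $T$ and $\Omega(N^{-d})$ to each edge of $G$.

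\emph{Step 2: if $|X|=N-o(N)$ and the type of $X$ lies in $\Lambda$, then $X$ is a disjoint union of edges of $H$.} A \emph{block} is a sequence of $4k$ edges. It \emph{absorbs} a $k$-set $D$ if its edges and $D$ are pairwise disjoint and their union is a disjoint union of edges.

Let $D=\{u_1,\dots,u_k\}$ have type in $T$. There are $\Omega(N^k)$ edges $\{v_1,\dots,v_k\}$ with each $v_i$ in the class of $u_i$, and these classes have size $\Omega(N)$. For each $i$ choose a walk $u_i=x_0,x_1,\dots,x_4=v_i$ and $d$-sets $\rho_1,\dots,\rho_4$ with $\rho_h+x_{h-1},\rho_h+x_h\in G$. There are $\Omega(N^{4k^2})$ choices with all vertices distinct. For each choice the $4k$ edges $\rho_h+x_h$ absorb $D$, because they can be replaced by the edges $\rho_h+x_{h-1}$ and $\{v_1,\dots,v_k\}$.

Draw edges independently with probabilities $kw_1(\sigma)/N$. There is a constant $\gamma>0$ such that a random block absorbs any given $D$ as above with probability at least $\gamma$, and contains an edge of any given type in $T$ with probability at least $\gamma$.

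Take $n=\lfloor pN\rfloor$ random blocks, where $p$ is a small constant on which the implied constants will not depend. Put $\beta=4k^2p$. Let $H'$ consist of the edges inside $X$ with type in $T$, so that $w_1(H\setminus H')=o(N)$. Write $w_1(u,v)=O(1/N)$ for the weight of the edges through $u\neq v$. By the inequalities of Hoeffding and Markov, there is an outcome in which:
\begin{itemize}
\item every $D$ with type in $T$ is absorbed by at least $\gamma n/2$ blocks, and every type in $T$ occurs in at least $\gamma n/2$ blocks;
\item $O(p^2N)$ pairs of drawn edges intersect, and $O(p^2N)$ drawn edges are not in $H'$;
\item for each $v$, the sum of $w_1(u,v)$ over drawn edges $\sigma$ and $u\in\sigma-v$ is at least $d\beta-p^2$.
\end{itemize}
The union $Z$ of the drawn edges has size $\beta N-O(p^2N)$. Discard the $O(p^2N)$ blocks having an edge that meets another drawn edge or is not in $H'$. The remaining blocks form a matching $M$.

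The edges through any three vertices weigh $O(N^{-2})$. By inclusion--exclusion, the edges that miss $Z$ and pass through a given vertex therefore weigh at most $1-d\beta+O(p^2)$. The edges of $H'$ missing $Z$ weigh at least $N/k-\beta N-o(N)$ in total. After rescaling, Lemma~\ref{nibble} gives a matching $M'\subseteq H'$ that misses $Z$ and has $(1-\beta-O(p^2))N/k$ edges.

The set $L\subseteq X$ not covered by $M\cup M'$ has size $O(p^2N)$, and its type lies in $\Lambda$. Using a fixed linear section of $\mathbb Z^T\to\Lambda$, write this type as $\sum_{t\in T}c_tt$ with integers $c_t=O(p^2N)$. For each negative $c_t$, remove $|c_t|$ edges of type $t$ from $M$ and add their vertices to $L$. Now $L$ splits into $O(p^2N)$ sets with types in $T$. If $p$ is small, each of them can be absorbed by its own intact block. This completes Step~2.

\emph{Step 3: correcting the sizes of the classes.} Merge $V_i$ and $V_{i'}$ whenever $e_i-e_{i'}\in\Lambda$, where the $e_i$ are the unit vectors. We obtain classes $U_1,\dots,U_s$. The \emph{shape} of $X$ is $(|X\cap U_i|)_i$. Adjacent edges with types in $T$ have the same shape. Call a shape \emph{dense} if $H$ has $\Omega(N^k)$ edges of this shape, and \emph{sparse} if it has $o(N^k)$.

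Put $g=s^22^{s^k}$ and $\theta=1/(4kg^2C)$. A vertex is \emph{rich} for a sparse shape if it lies in at least $\theta N^d$ edges of this shape. The set $S$ of vertices that are rich for some sparse shape has size $o(N)$. Divide each $U_i$ into \emph{parts} according to the set of sparse shapes for which a vertex is rich. There are at most $g$ pairs $(P,j)$ with $P$ a part and $1\le j\le s$.

Let $B$ consist of the edges that meet $S$ or have type outside $T$. Every perfect weighting gives $B$ weight $o(N)$. Since $H$ is irreducible, there are a component $J$ of $H\setminus B$ and a perfect weighting $w$ of $\bar J$. All edges of $J$ have the same shape $\kappa$.

For each $\sigma\in\bar J$ fix a representation $\sigma=\sigma_0-u+v$ with $u\in\sigma_0\in J$, where $u=v$ is allowed. Define the \emph{role} of $v$ in $\sigma$ to be the index $j$ with $u\in U_j$. The role of any other vertex of $\sigma$ is the index of its own class. Let $x_{Pj}$ be the sum of $w(\sigma)$ over all pairs consisting of an edge $\sigma$ and a vertex of $\sigma\cap P$ with role $j$. Then $\sum_jx_{Pj}=|P|$ and $\sum_Px_{Pj}=\kappa_jN/k$. The polytope
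$$
\lfloor x_{Pj}\rfloor\le n_{Pj}\le\lceil x_{Pj}\rceil,\qquad \sum_jn_{Pj}=|P|,\qquad \sum_Pn_{Pj}\ge\kappa_jq
$$
contains $x$ and has integer vertices, by total unimodularity. Choose a vertex $(n_{Pj})$ minimizing the sum of the entries for which $x_{Pj}<1/g$. This sum is less than $1$, so these entries vanish.

Call $(P,j)$ \emph{foreign} if $P\subseteq U_i$ with $i\ne j$. The edges contributing to such an $x_{Pj}$ form a family $E_{Pj}$ of weight $x_{Pj}$ and of shape $\kappa+e_i-e_j$. Their types are not in $T$, so $x_{Pj}=o(N)$. Each of them has at most one vertex in $S$, and such a vertex lies in $P$. We now build a matching $M_0$ of $o(N)$ edges by choosing, for each foreign pair, $n_{Pj}$ edges of the corresponding shape.

First treat the pairs with $n_{Pj}>0$ for which the shape is sparse and the vertices of $P$ are not rich for it. Take them in order of increasing $x=x_{Pj}\ge1/g$. While we treat such a pair, at most $kg\lceil x\rceil\le2kg^2x$ vertices are in use. The edges of $E_{Pj}$ through any one vertex weigh at most $C\theta$. So the vertices in use block weight at most $x/2$, and we can choose the edges from $E_{Pj}$ greedily.

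Next treat the pairs for which the vertices of $P$ are rich for the shape. Since $\sum_jn_{Pj}=|P|$, there are $n_{Pj}$ unused vertices in $P$. Extend each to an edge of this shape avoiding the $o(N)$ other vertices that are used or lie in $S$. Finally, choose the edges of dense shapes greedily.

The number of vertices of $U_j$ not covered by $M_0$ is $\sum_Pn_{Pj}-\kappa_j|M_0|\ge\kappa_j(q-|M_0|)$. So there is an uncovered set $X$ of shape $(q-|M_0|)\kappa$. Its type lies in $\Lambda$, by the definition of the $U_i$ and because $\kappa$ is the shape of an edge with type in $T$. By Step~2, $M_0$ extends to a matching of $q$ edges, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{main-sec}

We may take $W=f(\Delta)$, which is compact and of dimension at most $d$. Let $H(y)$ be the hypergraph of $d$-faces whose images contain $y$, and let $K$ be the $(d-1)$-skeleton of $\Delta$.

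We first arrange that
\begin{equation}\label{skeleton}
H(y)\text{ is not central for }y\in f(K).
\end{equation}
Take a map $h:\Delta\to\Delta$ sending every face into itself and a closed neighborhood $U$ of $K$ into $K$. Take $\lambda:\Delta\to[0,1]$ equal to $0$ on $K$ and to $1$ outside $\inte U$. Attach $K\times[0,1]$ to $W$ by $(x,1)\mapsto f(x)$. The result is a compact metrizable space of dimension at most $d$. Replace $f$ by the map equal to $(h,\lambda)$ on $U$ and to $f\circ h$ elsewhere. For $y\in W$ the hypergraph $H(y)$ can only shrink, and $y$ is not in the new image of $K$. For $y=(x,t)$ with $t<1$, all edges of $H(y)$ contain $x$, so $H(y)$ is not central. Hence it suffices to prove the theorem for the new map, which satisfies~\eqref{skeleton}. We keep the notation $f:\Delta\to W$ for it.

By Lemma~\ref{matching} it is enough to find an irreducible $H(y)$. Suppose there is none.

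Every face whose image contains a point sufficiently near $y$ has $y$ in its image. So there are finitely many closed sets $D_i$, with multiplicity at most $k$ and with interiors covering $W$, and points $y_i$ such that every face whose image meets $D_i$ has $y_i$ in its image. Take $B_i\subseteq H(y_i)$ as in Definition~\ref{red-def}, with $B_i=H(y_i)$ if $H(y_i)$ is not central. Put
$$
B(y)=H(y)\cap\bigcup_{D_i\ni y}B_i,\qquad I(y)=H(y)\setminus\bigcup_{\inte D_i\ni y}B_i .
$$
Then $H(y)=B(y)\cup I(y)$, and both families can only shrink when $y$ moves slightly. Choose a finite open cover $\{O_p\}$ of multiplicity at most $k$, and points $y'_p$, such that $B(y)\subseteq B(y'_p)$ and $I(y)\subseteq I(y'_p)$ for $y\in O_p$. Its nerve $P$ has dimension at most $d$.

For a simplex $\tau$ of $P$ put $O_\tau=\bigcap_{p\in\tau}O_p$. Let $H_\tau$ be the largest subfamily of $\bigcup_{y\in O_\tau}H(y)$ that has exchanges in itself, and put
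$$
B_\tau=H_\tau\cap\bigcup_{y\in O_\tau}B(y),\qquad I_\tau=H_\tau\cap\bigcup_{y\in O_\tau}I(y).
$$
These families can only grow when we pass to a face, and $H_\tau=B_\tau\cup I_\tau$. Take $p\in\tau$. The point $y'_p$ lies in at most $k$ sets $D_i$, so $w(B_\tau)<N/(2k)$ for every perfect weighting of $H_\tau$. It also lies in some $\inte D_i$, so every component $J$ of $I_\tau$ lies in a component of $H(y_i)\setminus B_i$. Hence $\bar J$, taken in $H_\tau$, is not central. Note also that $J$ has exchanges in $\bar J$ and that $\bar J\setminus J\subseteq B_\tau$.

We use chains mod $2$. Compose $f$ with a canonical map $W\to P$. Take a cellular approximation that sends each face into the smallest subcomplex containing its image, and let $\varphi:C_*(\Delta)\to C_*(P)$ be its chain map. Put $z_\tau=\varphi^*\tau\in C^{\dim\tau}(\Delta)$. If $z_\tau(\rho)\neq0$, then $f(\rho)$ meets $O_\tau$. For $\dim\tau=d$ the cochain $z_\tau$ is a cocycle, so its support lies in $H_\tau$. From~\eqref{skeleton} and the choice of the $B_i$ we also get:
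\begin{equation}\label{lower}
\text{if $\dim\tau<d$ and $z_\tau(\rho)\ne0$, then every $k$-set containing $\rho$ lies in $B_\tau$.}
\end{equation}

Form a complex $\tilde P$ with one copy $(\tau,J)$ of $\tau$ for every component $J$ of $I_\tau$. The faces of $(\tau,J)$ are the cells $(\tau',J')$ with $\tau'\subset\tau$ and $J'\supseteq J$. Let $Y$ be the mapping cylinder of $\tilde P\to P$. Its cells are the $\tau$, the $(\tau,J)$, and the prisms $\Pi(\tau,J)$ between them. Assign to these the triples $(H_c,J_c,B_c)$ equal to
$$
(H_\tau,H_\tau,B_\tau),\qquad(\bar J,J,\bar J),\qquad(\bar J,J,\bar J\cap B_\tau),
$$
respectively. Lemma~\ref{section} applies and gives a chain map $\psi:C_*(Y)\to C_*(\Delta)$.

The Hopf trace formula for $\psi\varphi$ gives $\sum_\tau\langle z_\tau,\psi\tau\rangle=1$. Every face in $\psi\tau$ lies in a $(k+1)$-set containing no edge of $B_\tau$. So the terms with $\dim\tau<d$ vanish by~\eqref{lower}. Writing $z_{\tau,J}$ for the part of $z_\tau$ supported in $J$, we obtain
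\begin{equation}\label{trace}
\sum_{\dim\tau=d}\ \sum_J\langle z_{\tau,J},\psi\tau\rangle=1 .
\end{equation}
Now substitute
$$
\tau=\partial\Pi(\tau,J)+(\tau,J)+\sum\Pi(\tau',J'),
$$
where the sum is over the facets $(\tau',J')$ of $(\tau,J)$.

Since $\delta z_\tau=0$, a $(k+1)$-set on which $\delta z_{\tau,J}$ is nonzero contains an edge of $J$ and an edge of $\bar J\setminus J\subseteq B_\tau$. No such set occurs in $\psi\Pi(\tau,J)$, so the first term contributes nothing. Neither does the second, since $\psi(\tau,J)$ contains no edge of $J$.

For the third term, fix $(\tau',J')$ with $\dim\tau'=d-1$ and a $d$-face $\sigma$ in $\psi\Pi(\tau',J')$. Its contribution is the sum of $z_{\tau,J}(\sigma)$ over all $(\tau,J)$ having $(\tau',J')$ as a facet. This is zero if $\sigma\notin J'$. If $\sigma\in J'$, then $\sigma\notin B_{\tau'}$. So whenever $\tau\supset\tau'$ and $z_\tau(\sigma)\ne0$, the edge $\sigma$ lies in exactly one component $J$ of $I_\tau$, and $J\subseteq J'$. The contribution is therefore
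$$
\sum_{\tau\supset\tau'}z_\tau(\sigma)=\delta z_{\tau'}(\sigma),
$$
which is zero by~\eqref{lower}. Thus the left side of~\eqref{trace} vanishes, a contradiction. \qed

\section{Switching classes of graphs}\label{switch-sec}

A \emph{marked graph} is a graph in which some edges are marked. \emph{Switching} at a vertex set $c$ reverses the adjacency of every pair with exactly one vertex in $c$, except that marked edges stay as they are. Without marks this is Seidel's switching~\cite{seidel}. The set $c$ and its complement, the two \emph{sides} of the switching, act in the same way.

To \emph{resolve} a marked edge is to unmark it or delete it. For a pair $\tau$, let $G^\tau$ be $G$ with $\tau$ made a marked edge. The notation $G-\tau$ means deletion of the vertices of $\tau$, and $K(X,Y)$ is the complete bipartite graph.

Let $\nu(G)$ be the matching number, and let $\mu(G)$ be its minimum over all switchings of $G$. A triple of vertices is \emph{odd} if it spans a marked edge or an odd number of edges. This is invariant under switching, so an odd triple contains an edge in every switching. A vertex set \emph{splits} if it is a disjoint union of odd triples.

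A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching. Deleting a nonempty set $Z$ from such a graph leaves fewer than $|Z|$ odd components. In particular, it is not bipartite unless it is a single vertex. We use the Gallai--Edmonds theorem in the following form, see \cite[Theorem~2.2.3]{die}.

\begin{lem}
Every graph $G$ has a \emph{barrier}: a vertex set $S$ such that all components $P$ of $G-S$ are factor-critical and $\nu(G)=|S|+\sum_P(|P|-1)/2$.
\end{lem}

If $G$ has $n$ vertices, then $G-S$ has $n-2\nu(G)+|S|$ components. Every maximum matching matches the vertices of $S$ into different components. Switching at a subset of $S$ does not increase $\nu$.

\begin{lem}\label{split}
If an unmarked graph $G$ has $3a$ vertices and $\mu(G)=a\ge3$, then its vertex set splits.
\end{lem}

\begin{proof}
Assume $\nu(G)=a$ and take a barrier $S$, so that there are $a+|S|$ components. Create the same number of \emph{demands}. For $x\in S$, the demand $x^+$ accepts any component containing a neighbor of $x$, and $x^-$ accepts any component containing a non-neighbor. Each component $P$ makes $(|P|-1)/2$ demands, which accept all components except $P$.

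Suppose the demands can be matched to the components. Choose in each component a vertex suitable for the demand matched to it, and match the rest of the component perfectly. Join each $x\in S$ to the two vertices chosen for $x^\pm$. Join the matching edges of $P$ to the vertices chosen for the demands of $P$. These $a$ triples span one edge each.

We check Hall's condition. A set containing both $x^+$ and $x^-$ accepts all components. For a set of demands $x^\pm$ with distinct $x$, switch at the vertices with a minus sign. Since $\mu(G)=a$, the set $S$ is still a barrier, and a maximum matching satisfies these demands. A set containing a demand of $P$ can violate the condition only if it consists of all demands and none accepts $P$. Then $S=\emptyset$, $|P|=2a+1$, and the other $a-1$ vertices are isolated.

In this last case it suffices to find an odd triple in $P$ whose complement in $P$ has a perfect matching. Suppose there is none. Then each $u\in P$ is adjacent to exactly one end of each edge of each perfect matching of $P-u$. Fix $u$ and such a matching $x_1y_1,\dots,x_ay_a$, with $u$ adjacent to the $x_i$. Since $P$ is factor-critical, $\{u,y_1,\dots,y_a\}$ is not independent, and we may assume $y_1y_2$ is an edge.

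Every vertex of the $5$-cycle $ux_1y_1y_2x_2$ is then adjacent to exactly one of $x_3,y_3$. Two consecutive vertices $p,p'$ are adjacent to the same one. Take two disjoint edges of the cycle, one of them $pp'$, and match the fifth vertex to its neighbor among $x_3,y_3$. The other of $x_3,y_3$ is now uncovered and is adjacent to both or neither of $p,p'$. This is a contradiction.
\end{proof}

\begin{defn}
Let $G$ be a marked graph on a set $V$ of $3j+1$ vertices. It is \emph{low} if $\mu(G)\le j$. A pair $\tau$ is \emph{free} if $\mu(G-\tau)\le j-1$. The graph is \emph{of type} I, II or III if some switching of it agrees with the unmarked \emph{model} below on all pairs that are not \emph{loose}.
\begin{itemize}
\item[I.] $V=U_1\sqcup U_2\sqcup U_3\sqcup\{x\}$ with $|U_i|=j$. The model is $K(U_1,U_2)$. The loose pairs are those containing $x$ and those inside $U_3$.
\item[II.] $V=U_1\sqcup U_2\sqcup U_3$ with sizes $j,j+1,j$. The model is $K(U_1,U_2)$. The loose pairs are those inside $U_3$ and those inside a triple $T=\{s,p,p'\}$, where $s\in U_1$ and $p,p'\in U_2$.
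\item[III.] $V=U_1\sqcup U_2\sqcup U_3\sqcup\{w\}$ with $|U_i|=j$. The model is $K(U_1,U_2)\cup K(\{w\},U_3)$. The loose pairs are those inside a triple $T=\{t_1,t_2,t_3\}$, where $t_i\in U_i$.
\end{itemize}
We call $G$ \emph{tame} if it is low or of one of these types.
\end{defn}

In types I and II we write $F$ for the graph inside $U_3$ in the switching just described. On $U_1\cup U_2\cup U_3$ the three graphs $K(U_i,U_{i'})$ are switchings of each other. So the $U_i$ play symmetric roles in type I when $F$ has no edges. They also do so in type III, where the odd triples of the model are those meeting three of the four parts. Being low, or of a given type, is preserved by resolving marked edges.

Suppose $V=U_1\sqcup U_2\sqcup U_3$ with sizes $j,j,j+1$, and let $F$ be a marked graph on $U_3$. The graphs $K(U_1,U_3)\cup F$ and $K(U_2,U_3)\cup F$ differ by switching at $U_3$. If $F$ has an edge, we call them a \emph{special pair}. Each then consists of a factor-critical component and $j$ isolated vertices.

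\begin{lem}\label{two}
Let $j\ge3$ and $e\in\{0,1\}$. Let $G$ be a marked graph on a set $V$ of $3j+1+e$ vertices with $\nu(G)\le j$. Let $G'$ be a switching of $G$, and let $\tau$ be empty or a pair, with $\nu(G'-\tau)\le j-|\tau|/2$. Let $S,S'$ be barriers of $G$ and $G'-\tau$. Then one of the following holds:
\begin{itemize}
\item[(a)] a side of the switching lies in $S\cup S'\cup\tau$, and $\mu(G^\tau)\le j$ if $\tau$ is a pair;
\item[(b)] $e=0$, $\tau=\emptyset$, and $G,G'$ form a special pair;
\item[(c)] $e=0$, $\tau$ is a pair, and $G^\tau$ is tame.
\end{itemize}
\end{lem}

\begin{proof}
Suppose a side $c$ lies in $S\cup S'\cup\tau$. Switching $G$ at $c\cap S$ gives the same graph $G''$ as switching $G'$ at $c\setminus S$. So $\nu(G'')\le j$ and $\nu(G''-\tau)\le j-|\tau|/2$, which gives (a).

Otherwise $V_0=V\setminus(S\cup S'\cup\tau)$ meets both sides. Call the components of $G-S$ \emph{red} and those of $G'-\tau-S'$ \emph{blue}. There are at least $j+1+e+|S|$ red and at least $j+1+e+|S'|$ blue components, so at least $2j>4$ components meet $V_0$. Any two vertices of $V_0$ on opposite sides lie in a common red or blue component.

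We claim that there are a red component $A$ and a blue component $A'$ as in one of the three cases below. The claim is symmetric in the colors, so assume that a red $A$ meets both sides within $V_0$. If $V_0\setminus A$ is empty, we have Case~2. If it is nonempty and lies on one side, we have Case~3. If it meets both sides, then $V_0$ is covered by at most two blue components. Were there two, $V_0\setminus A$ would lie in one red component, and only four components would meet $V_0$. So we have Case~1.

\emph{Case 1: $V_0\subseteq A'$.} At least $j$ other blue components lie in $S$. Hence $|S|=j$, $A'=V_0$, and $G-S$ has no edges. Then $G'[A']$ is complete bipartite with both sides nonempty, which is impossible.

\emph{Case 2: $V_0\subseteq A$.} At least $j+e+|S|$ other red components lie in $(S'\cup\tau)\setminus A$. Since $G[A]$ is not bipartite, $G'[A]$ has an edge. On the other hand,
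$$
|(S'\cup\tau)\setminus A|+\nu(G'[A])\le|S'\cup\tau|+\nu(G'-\tau-S')\le j+|\tau|/2 .
$$
So $\tau$ is a pair, $e=0$, $S=\emptyset$, and equality holds throughout. The set $U_3=V\setminus A$ consists of $j$ isolated vertices of $G$. Either the edges of $G'[A]$ form a star with center $x$ and $\tau\subseteq U_3+x$, or they form a triangle $T$ and $\tau\subseteq U_3$.

For a star, $G[A-x]$ is complete bipartite and has a perfect matching, so $G^\tau$ is of type I. For a triangle, $G[A]$ agrees with some $K(U_1,U_2)$, $|U_1|<|U_2|$, except on pairs inside $T$. Factor-criticality forces $|U_1|=j$ and $|T\cap U_2|\ge2$. If $T\subseteq U_2$, then switching $G^\tau$ at $U_2$ isolates $U_1$, so $G^\tau$ is low. Otherwise it is of type II.

\emph{Case 3: $V_0\subseteq A\cup A'$, and the part $L$ of $V_0$ on one side lies in $A\cap A'$.} Let $h\ge j+e+|S'|-|S|$ be the number of blue components other than $A'$ that miss $S$. The graphs $G$ and $G'$ agree on $V_0\setminus L$. So these are odd components of $G[A]-Z$, where $Z=L\cup(A\cap(S'\cup\tau))$. Hence $|Z|\ge h+1$ and
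$$
j\ge|S|+(|A|-1)/2\ge|S|+h\ge j+e+|S'| .
$$
All these estimates are equalities. Thus $e=0$, $S'=\emptyset$ and $|Z|=j+1-|S|$. The set $A\setminus Z$ consists of $h$ one-vertex blue components. The vertices of $S$ lie in distinct blue components other than $A'$. The red components other than $A$ are single vertices, forming a set $U_2$ of size $j+|S|$.

It follows that $A'=L\cup(U_2\setminus\tau)$, and that $U_1=S\cup(A\setminus Z)$ consists of $j$ isolated vertices of $G'-\tau$. The set $U_2\setminus\tau$ is independent in the factor-critical graph $G'[A']$, so $|L|>|U_2\setminus\tau|$. This reads
$$
2|S|+|\tau\cap Z|\le|\tau\cap U_2|,
$$
and leaves four possibilities.
\begin{itemize}
\item $\tau=S=\emptyset$. Then (b) holds with $U_3=L$.
\item $S=\emptyset$ and $\tau$ is a pair in $U_2$. Switching $G^\tau$ at $L$ isolates $U_1$, so $G^\tau$ is low.
\item $S=\emptyset$ and $\tau$ joins $x\in Z$ to $U_2$. Then $G^\tau$ is of type I with $U_3=L$.
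\item $S=\{s\}$ and $\tau$ is a pair in $U_2$. Then $G^\tau$ is of type II with $U_3=L$ and $T=\tau+s$.\qedhere
\end{itemize}
\end{proof}

In type I, call a class $U_i$ \emph{clean} if some switching of $G$ isolates all its vertices. Call a graph of type II or III \emph{full} if each of the three pairs in $T$ is marked or differs from the model and, in type II, $F$ has an edge.

\begin{lem}\label{tame}
Let $j\ge5$ and $|V|=3j+1$.
\begin{itemize}
\item[(i)] If $G$ is tame and $\tau$ is free, then $G^\tau$ is tame.
\item[(ii)] A graph of type {\rm I} is low if and only if it has a clean class. If it is not low, it determines $x$ and the unordered partition $\{U_1,U_2,U_3\}$.
\item[(iii)] A graph of type {\rm II} or {\rm III} is full if and only if it is neither low nor of type {\rm I}. A full graph determines its loose pairs and, up to switching, its model.
\end{itemize}
\end{lem}

\begin{proof}
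For low $G$, claim (i) is contained in Lemma~\ref{two}. Note that in a low graph every odd triple contains a free pair, namely an edge of a switching with $\nu\le j$.

For a free pair $\tau$ we denote by $G'$ a switching with $\nu(G'-\tau)\le j-1$. Then
\begin{equation}\label{nosplit}
V\setminus(\tau\cup\rho)\text{ does not split for any edge $\rho$ of }G'-\tau .
\end{equation}
In all three types, a subset of $U_1\cup U_2\cup U_3$ with class sizes $(j-1,j-1,j-1)$ splits into transversal triples, chosen to contain no pair from $T$. In types I and II, if $F$ has an edge, then subsets with sizes $(j-2,j-1,j)$ or $(j-1,j-2,j)$ also split: one of the triples uses this edge.

\emph{Type I.} Loose pairs are free. Indeed, after deleting a pair containing $x$, we can isolate $U_1$ or $U_2$, leaving $2j-1$ vertices. After deleting $\tau\subseteq U_3$, we can make all edges meet $(U_3\setminus\tau)+x$. Marking a loose pair preserves the type. If $F$ has no edges, the same applies to pairs inside $U_1$ or $U_2$.

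Let $\tau$ be any other free pair and put $X=V\setminus(\tau+x)$. Up to renaming the classes, there are two cases.
\begin{enumerate}
\item $\tau$ joins $U_1$ to $U_3$, or $\tau\subseteq U_1$ and $F$ has an edge. Put $D=U_2$.
\item $\tau=u_1u_2$ with $u_i\in U_i$, and $F$ has an edge. Put $D=X$.
\end{enumerate}
In both cases $X-u$ splits for every $u\in D$. By~\eqref{nosplit}, $x$ has no neighbor in $D$ in the graph $G'$. Let $G_0$ be the restriction of $K(U_1,U_3)\cup F$ to $X$. It is a switching of $G'[X]$ with at most $2j-1$ non-isolated vertices. So both graphs have matching number $j-1$. Their barriers miss $D$, because each $u\in D$ is missed by a maximum matching. By Lemma~\ref{two}, with $j-1$ in place of $j$ and no pair deleted, either $D$ lies on one side of the switching or $G_0,G'[X]$ form a special pair.

In case (1) the pair is not special, since $G_0$ has $j$ isolated vertices. So $U_2$ is clean, and $G^\tau$ is low.

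In case (2) the vertex $x$ is isolated in $G'-\tau$, along with a set $I\subseteq X$ of $j-1$ vertices. If $G'[X]=G_0$, then $I=U_2-u_2$. Otherwise $I$ is independent in $G_0$ and is joined by unmarked edges to all other non-isolated vertices of $G_0$. Then either $I=U_1-u_1$, or $I=U_3-w$ and $F=K(\{w\},I)$ for some $w$. Put $x$ into the class of $I$ and take $T=\tau+x$. We see that $G^\tau$ is of type II in the first two situations and of type III in the third. This proves (i) for type I. Note that in case (2), for $i=1,2$, the vertex $x$ is joined in the model switching to all or none of $U_i-u_i$, without marks.

A clean class makes $G$ low. Suppose no class is clean. Then case (1) does not occur, and by the last remark case (2) occurs for at most one pair. So some transversal triple contains no free pair, and $G$ is not low. Moreover, $x$ is the only vertex all of whose pairs are free. The $j$-subsets of $V-x$ in which all pairs are free are $U_3$ and, if $F$ has no edges, $U_1$ and $U_2$. Any one of them determines the other two classes through the odd triples. This proves (ii).

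\emph{Types II and III.} Suppose $G$ is not full. In type II it is low if $F$ has no edges. It is also low if $pp'$ is as in the model: switch at $U_1$ and delete $s$, leaving $2j-1$ non-isolated vertices. If $sp$ is as in the model, $G$ is of type I with $x=p'$. In type III, if $t_1t_2$ is as in the model, $G$ is of type I with $x=t_3$ and third class $U_3-t_3+w$. The other pairs of $T$ are symmetric to these.

Now let $G$ be full. We show that the free pairs are exactly the loose ones. Deleting a pair inside $T$ allows us to isolate a class of $j$ vertices, so such a pair is free. Deleting $\tau\subseteq U_3$ in type II allows us to make every edge meet $U_3\setminus\tau$ or lie in $T$, so this pair is free too.

Conversely, let $\tau$ be free and meet $T$. By symmetry assume that it meets the pair $sp$, respectively $t_1t_2$. Reset this pair to the model, which does not change $G-\tau$. We get a graph of type I with no clean class and with an edge in its third class. There case (2) can occur only for the pair just reset. By the description of free pairs above, $\tau\subseteq T$.

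Finally, let $\tau$ be free, not loose, and disjoint from $T$. In type II, the set $U_2\setminus\tau$ contains an odd triple through $p,p'$, and hence an edge $\rho$ of $G'$. If $\tau$ meets $U_1$, this contradicts~\eqref{nosplit}. If $\tau$ misses $U_1$, take a $4$-cycle of pairs $s\,p\,u_1u_2$ with $u_i\in U_i\setminus(T\cup\tau)$. It contains a marked edge or an odd number of edges, in every switching. So $G'-\tau$ has an edge $\rho$ between $U_1$ and $U_2$, again contradicting~\eqref{nosplit}.

In type III such $4$-cycles give an edge $\rho$ of $G'-\tau$ between any two of the $U_i$. Choose it so that $\tau\cup\rho$ meets all three. The remaining vertices split, with $w$, if it remains, replacing the missing vertex of the short class. This contradicts~\eqref{nosplit} as well.

So marking a free pair preserves the type, which completes (i). A full graph is not low, since a transversal triple missing $T$ contains no free pair. It is not of type I, since no vertex has all its pairs free. Its loose pairs are its free pairs, and the classes are recovered from the odd triples containing no loose pair. This proves (iii).
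\end{proof}

\section{Proof of Theorem~\ref{plane}}\label{plane-sec}

The numbers $2\le r\le5$ are prime powers, so let $j=r-1\ge5$. Let $V$ be the vertex set of the simplex, $|V|=3j+1$.

A point $g$ of the cube $[0,1]^{\binom V2}$ defines a marked graph, whose edges are the pairs with $g>0$ and whose marked edges are those with $0<g<1$. The group $\Gamma=\mathbb F_2^V$ of subsets of $V$ acts on the cube by switching: $c$ replaces $g(\rho)$ by $1-g(\rho)$ whenever $|\rho\cap c|=1$. The element $V\in\Gamma$ acts trivially. The tame graphs form an invariant subcomplex $Z$.

\begin{lem}\label{cover}
There is a $\Gamma$-equivariant double cover $L\to Z$ whose sheets are interchanged by $V\in\Gamma$. It has a continuous section $\ell$ over $Z_*=\{g:\nu(g)\le j\}$ such that $\ell(cg)=c\,\ell(g)$ whenever $|c|=1$ and $g,cg\in Z_*$.
\end{lem}

\begin{proof}
For each marked graph $G$ with $\nu(G)\le j$ fix a set $S^*(G)$ of at most $j$ vertices. If $G$ belongs to a special pair, take its isolated vertices; in this case $\emptyset$ is a barrier. Otherwise take a barrier. By Lemma~\ref{two}, a switching between two such graphs $G,G'$ has a side contained in $S^*(G)\cup S^*(G')$. Call this side \emph{distinguished}. Since $3j<|V|$, it is unique, and distinguished sides add in $\Gamma$ when switchings are composed.

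A side with at most $j$ vertices is distinguished, because its complement has more than $2j$. For $K(U_1,U_3)\cup F$ and $K(U_2,U_3)\cup F$, with sizes $j,j,j+1$, the distinguished side is $U_1\cup U_2$. This remains true if $F$ has no edges, as we see by passing through $K(U_1,U_2)$.

It follows that the distinguished side does not change when a marked edge is resolved. For a special pair we have just seen this. For any other pair, the proof of Lemma~\ref{two}(a) factors the switching into two switchings of size at most $j$, through a graph with $\nu\le j$. This factorization survives the resolution.

For $g$ in the complex $Z_0=\Gamma Z_*$ of low graphs, let $L_g$ be the set of $c\in\Gamma$ with $cg\in Z_*$, where $c$ and $c'$ are identified if $c+c'$ is the distinguished side for $cg,c'g$. It has two elements, $[c]$ and $[c+V]$. By the previous paragraph the identifications are locally constant on the intersections of the subcomplexes $cZ_*$. So we get a double cover of $Z_0$. Let $b\in\Gamma$ send $[c]\in L_g$ to $[c+b]\in L_{bg}$, and put $\ell(g)=[\emptyset]$. This has the required properties over $Z_0$.

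Next, let $Z_\pi$ be the complex of graphs of type I with given $x$ and given unordered partition. By Lemma~\ref{tame}(ii), different $Z_\pi$ intersect only inside $Z_0$. Over $Z_\pi$ take the cover $Z_\pi\times\mathbb F_2$, where $c\in\Gamma$ adds its coordinate $c_x$ to the second factor. For $g\in Z_\pi\cap Z_0$ there is $c$ such that $cg$ isolates one of the classes, and we glue $[c]\in L_g$ to $(g,c_x)$.

To see that this is well defined, we check that the distinguished side between two such graphs omits $x$. If they isolate the same class, this side is empty. If they isolate, say, $U_1$ and $U_2$, then they differ by switching at $U_3$ or at $U_3+x$. The distinguished side is $U_3$ in the first case and $U_1\cup U_2$ in the second. The gluing is equivariant, and it is continuous because each $c$ serves on a closed set. Thus $L$ extends to $Z_1=Z_0\cup\bigcup_\pi Z_\pi$.

It remains to retract $Z$ equivariantly onto $Z_1$ and pull $L$ back. For $g$ of type II or III, switch it to agree with the model off the loose pairs. Let $d_\rho\in[0,1]$ be its distance from the model on a loose pair $\rho$. Let $m$ be the minimum of the three numbers $d_\rho$ with $\rho\subset T$ and, in type II, of $\max_{\rho\subset U_3}d_\rho$. Replace each $d_\rho$ by $\max(d_\rho-m,0)$ and switch back. This moves only full graphs, and makes them not full. By Lemma~\ref{tame}(iii) these maps combine into the required retraction.
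\end{proof}

Suppose that $f:\Delta^{3j}\to\mathbb R^2$ has no $r$-Tverberg point. This persists under small perturbations. So, as in~\cite{sz}, we may assume that $f$ draws the complete graph on $V$ piecewise linearly and in general position.

For $y\notin f(V)$ choose a generic path to $y$ from a fixed distant point. Define a marked graph $G_y$ as follows. A pair $\rho$ is marked if $y\in f(\rho)$. Otherwise it is an edge if the path crosses $f(\rho)$ an odd number of times. Changing the path by a loop switches $G_y$ at the set of vertices around which the loop winds an odd number of times. If a triple $\sigma$ is odd in $G_y$, then $f(\partial\sigma)$ contains $y$ or has odd winding number around it. Hence $y\in f(\sigma)$. The switching class of $G_y-v$ also makes sense at $y=f(v)$.

We claim that for every pair $\tau$ and every vertex $v$,
\begin{equation}\label{walls}
\mu(G_y-\tau)\le j-1\ \text{ for } y\in f(\tau),\qquad \mu(G_{f(v)}-v)\le j-1 .
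\end{equation}
The first inequality holds at a generic point of an edge $\tau$ on the boundary of the unbounded region, where $G_y-\tau$ can be taken empty. Move along $f(\tau)$. The switching class of $G_y-\tau$ changes only at crossings with edges $\tau'$ disjoint from $\tau$.

Suppose the inequality holds just before such a crossing $y$. Then the unmarked graph $G_y-\tau-\tau'$, which has $3(j-1)$ vertices, satisfies $\mu\le j-1$. If equality held, Lemma~\ref{split} would give $j-1$ odd triples, and together with $\tau$ and $\tau'$ they would make $y$ an $r$-Tverberg point. So $\mu(G_y-\tau-\tau')\le j-2$. Apply Lemma~\ref{two} on $V\setminus\tau$ to the pair $\tau'$, with $j-1$ in place of $j$ and $e=1$. It shows that the inequality holds at the crossing, and hence just after it.

At an end $v$ of $\tau$ we obtain $\mu(G_{f(v)}-v)\le j$. Equality would make $f(v)$ an $r$-Tverberg point, again by Lemma~\ref{split}. This gives the second inequality at $v$, and therefore the first at the start of every edge leaving $v$. So~\eqref{walls} holds everywhere.

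As $y$ moves in $\mathbb R^2\setminus f(V)$, the graph $G_y$ changes by resolving marked edges and by marking pairs, which are free by~\eqref{walls}. Far away it is empty. By Lemma~\ref{tame}(i), every $G_y$ is tame.

Let $M$ be a large disk with small open disks around the points $f(v)$ removed. Let $\tilde M\to M$ be the $\Gamma$-covering given by the winding numbers mod $2$ around these points. A point $\tilde y\in\tilde M$ over $y$ specifies a graph $G_{\tilde y}$ in the switching class of $G_y$. Define an equivariant continuous map $\gamma$ from $\tilde M$ to the cube by
$$
\gamma(\tilde y)(\rho)=\tfrac12\pm\min\big(\tfrac12,\ \operatorname{dist}(y,f(\rho))/\eta\big),
$$
with the plus sign when $\rho$ is an edge of $G_{\tilde y}$. By compactness, for small $\eta>0$ the marked graph of $\gamma(\tilde y)$ is always obtained from the graph at a nearby point by resolving marked edges. So $\gamma$ maps to $Z$, and $\gamma^*L/\Gamma$ is a double cover of $M$.

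By~\eqref{walls}, the small circle around $f(v)$ lifts to a path that $\gamma$ maps into $Z_*$. Its ends differ by $\{v\}\in\Gamma$. The section $\ell$ shows that the double cover is trivial over this circle. The outer circle lifts to a path on which $\gamma=0$, and its ends differ by $V\in\Gamma$. So the double cover is nontrivial over the outer circle. But in $M$ the outer circle is homologous to the sum of the small ones. This contradiction proves the theorem. \qed

\end{document}
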